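# Uniform mixing for congruence subgroups of $\mathrm{SL}_2(\mathbb Z)$ at a rate depending only on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma<\mathrm{SL}_2(\mathbb Z)$ be non-elementary and finitely generated, with critical exponent $\delta$. We show that the matrix coefficients of $L^2(\Gamma(q)\backslash \mathrm{SL}_2(\mathbb R))$ that do not come from a bounded level are smaller than the main term by a factor $e^{-\eta t}$. The rate $\eta$ depends only on $\delta$, and there is no loss in $q$. This gives the mixing theorem of Oh and Winter for every level, with the optimal dependence on the level. It also excludes new resonances from $\Re s>\delta-\eta$. The rate cannot exceed $\delta/2$, and we use theta series to show that for some $\Gamma$ it must be strictly smaller.

## 1. Introduction

### 1.1. Uniform exponential mixing

Let $G=\mathrm{SL}_2(\mathbb R)$, and let $\Gamma<\mathrm{SL}_2(\mathbb Z)$ be non-elementary and finitely generated, with critical exponent $\delta$. Write $\Gamma(q)$ for the kernel of reduction modulo $q$ on $\Gamma$, and put $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$. Fix a Haar measure, a left invariant metric and a compact set $\mathcal Q\subset G$. A *test function* of level $q$ is a real $C^1$ function on $\Gamma(q)\backslash G$ supported in the image of $\Gamma\mathcal Q$. We study
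$$\langle a_t\psi_1,\psi_2\rangle=\int_{\Gamma(q)\backslash G}\psi_1(ga_t)\psi_2(g)\,dg .$$

For convex cocompact $\Gamma$, Oh and Winter [OW, Theorem 1.1] obtained the formula (1.1) below with the error term $O(q^Ce^{-\eta t}\|\psi_1\|_{C^1}\|\psi_2\|_{C^1})$, for square-free $q$ prime to a fixed integer. They noted that $q^3$ would be optimal. The square-free condition has since been removed, and the result extended to $\mathrm{SO}(n,1)$; see [MOW, Sa1, Sa2]. These works keep the coprimality condition and an unspecified power of $q$, and their rate depends on $\Gamma$.

We measure test functions by
$$\mathcal S(\psi)=\sup_{g\in G}\Big(\sum_{\gamma\in\Gamma(q)\backslash\Gamma}|\psi(\gamma g)|^2+|\nabla\psi(\gamma g)|^2\Big)^{1/2}.$$

**Theorem 1.1.** *Let $\Gamma$ be convex cocompact. There is $\eta>0$ such that for every $q\ge1$, all test functions of level $q$ and all $t\ge0$,*
$$e^{(1-\delta)t}\langle a_t\psi_1,\psi_2\rangle=\frac{m_q^{\rm BR}(\psi_1)\,m_q^{\rm BR_*}(\psi_2)}{m_q^{\rm BMS}(\Gamma(q)\backslash G)}+O\big(e^{-\eta t}\mathcal S(\psi_1)\mathcal S(\psi_2)\big).\tag{1.1}$$
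*The implied constant depends only on $\Gamma$ and $\mathcal Q$. In particular, the error is $O([\Gamma:\Gamma(q)]\,e^{-\eta t}\|\psi_1\|_{C^1}\|\psi_2\|_{C^1})$.*

The Burger–Roblin and Bowen–Margulis–Sullivan measures are those of [OW], lifted to $G$ so as to be invariant under $-e$.

Our main result is that, apart from finitely many levels, the rate is governed by $\delta$ alone. Given an integer $q_0$, let $\psi^{\rm old}$ be the average of $\psi$ over $\Gamma(q)\backslash\Gamma((q,q_0))$, and put $\psi^{\rm new}=\psi-\psi^{\rm old}$.

**Theorem 1.2.** *For each $\delta\in(0,1]$ there is $\eta=\eta(\delta)>0$ with the following property. For every non-elementary finitely generated $\Gamma<\mathrm{SL}_2(\mathbb Z)$ of exponent $\delta$ there is $q_0$ such that, for every $q\ge1$, all test functions of level $q$ and all $t\ge0$,*
$$e^{(1-\delta)t}\,|\langle a_t\psi_1^{\rm new},\psi_2^{\rm new}\rangle|\ll_{\Gamma,\mathcal Q} e^{-\eta t}\,\mathcal S(\psi_1)\mathcal S(\psi_2).\tag{1.2}$$

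**Remark 1.3.**

1. The factor $[\Gamma:\Gamma(q)]\le q^3$ is optimal. For functions lifted from $\Gamma\backslash G$, the error in (1.1) is exactly this multiple of the error at level one.
2. For $(q,q_0)=1$, the rate in (1.1) is the smaller of $\eta(\delta)$ and the rate at level one. The latter cannot be bounded in terms of $\delta$, because cyclic covers have the same exponent and have resonances accumulating at $\delta$ [JNS].

Call $\eta$ *admissible* for $\Gamma$ if there is $q_0$ such that (1.2) holds for every $\mathcal Q$. Square-root cancellation would make every $\eta<\delta/2$ admissible. This is the most one could ask for, and it is false in general.

**Theorem 1.4.**

1. *If $\Gamma$ is convex cocompact, every admissible rate is at most $\delta/2$.*
2. *There is a convex cocompact $\Gamma<\mathrm{SL}_2(\mathbb Z)$ whose admissible rates have supremum strictly less than $\delta/2$.*

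### 1.2. Uniform resonance free region

Resonances are the poles of the continued resolvent $(\Delta-s(1-s))^{-1}$, where $\Delta\geq 0$ is the Laplacian. Gaps that are uniform in $q$ but depend on $\Gamma$ were obtained in [BGS, OW, MOW, So]. Gaps depending only on $\delta$ are due to Gamburd [Ga], for $\delta>5/6$ and large prime $q$, and to Calderón and Magee [CM], for Schottky groups with $\delta>4/5$ and $q$ without small prime factors. We obtain such a gap for all $\delta$ and all $q$.

**Theorem 1.5.** *One can choose $\eta(\delta)$ and $q_0$ in Theorem 1.2 so that, for every $q$, the surfaces $\Gamma(q)\backslash\mathbb H^2$ and $\Gamma((q,q_0))\backslash\mathbb H^2$ have the same resonances in $\{\Re s>\delta-\eta(\delta)\}$, with the same multiplicities.*

For convex cocompact $\Gamma$, Jakobson and Naud [JN] conjecture that the resonances in any half plane $\Re s\geq\sigma>\delta/2$ are independent of $q$. We do not settle this conjecture. Theorem 1.4(2) concerns norms and does not produce poles. We also give no numerical value for $\eta(\delta)$, whereas the gaps of [Ga, CM] are explicit.

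### 1.3. On the proofs

Section 2 reduces the problem to two bounds for congruence transfer operators. The bound at large frequency, in Section 3, comes from the Fourier decay theorem of Bourgain and Dyatlov [BD]. This use of it is due to Magee and Naud [MN].

The bound at small frequency, in Section 4, needs expansion modulo every $q$ with an exponent that does not depend on the generators. The theorem of Bourgain and Varjú [BV] does not give this uniformity. A recent flattening theorem of Zhang [Zh] would supply it, and our Proposition 4.2 can be deduced from his theorem and Lemma 4.3. We give a short independent proof, which treats all moduli at once. It follows the scheme of Bourgain and Gamburd [BG] and, like Helfgott [He], works with traces. The identity $a+a^{-1}=\operatorname{tr}a$ shows that the trace set of an approximate group is nearly invariant under multiplication by many small integers. An elementary sum-product argument in $\mathbb Z$ then finishes the proof.

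Sections 5 and 6 deduce Theorems 1.1, 1.2 and 1.5. Section 7 proves Theorem 1.4. It rests on the classical fact that theta series have eigenvalue $3/16$ in weight $1/2$. The Weil representation plays a related role in [BH], and our trial function is modelled on those used for Pauli operators in [EKP].

## 2. Congruence transfer operators

### 2.1. Conductors

Put $G_q=\mathrm{SL}_2(\mathbb Z/q)$. The *conductor* of an irreducible congruence representation of $\mathrm{SL}_2(\mathbb Z)$ is the least $q$ such that it factors through $G_q$. A unitary representation of a subgroup has *conductor at least $m$* if it embeds in a sum of irreducible congruence representations of conductor at least $m$.

Let $V_q=\ell^2(\Gamma(q)\backslash\Gamma)$ carry the right regular representation. Let $V_q^{\rm new}$ be the orthogonal complement of the $\Gamma((q,q_0))$-invariant vectors.

**Lemma 2.1.** *Given $m$, there is $q_0$ such that every $V_q^{\rm new}$ has conductor at least $m$.*

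*Proof.* By strong approximation [We], the closure of $\Gamma$ in $\mathrm{SL}_2(\hat{\mathbb Z})$ contains a principal congruence subgroup, say of level $q_*$. Take $q_0=q_*\,m!$. The image of $\Gamma((q,q_0))$ in $G_q$ is then the whole kernel $N$ of $G_q\to G_{(q,q_0)}$. Extension by zero embeds $V_q^{\rm new}$ in the orthogonal complement of $\ell^2(G_q)^N$. The constituents of this complement have conductors that do not divide $q_0$. ∎

### 2.2. Symbolic dynamics

In Sections 2, 3 and 5, $\Gamma$ is convex cocompact. Let $\Gamma_1=\Gamma(3)$, which is torsion-free and hence a Schottky group [Bo, Theorem 15.3]. We conjugate it in $G$, which affects none of our estimates, so that the following holds. There are disjoint compact intervals $I_a\subset\mathbb R$, indexed by the free generators and their inverses, such that $a$ maps the exterior of $I_{a^{-1}}$ into $I_a$.

Put $I=\bigcup I_a$. For $x\in I_a$, write $\gamma\to x$ if the reduced word $\gamma$ does not end in $a^{-1}$. If $\gamma$ has bottom row $(c,d)$, put $j(\gamma,x)=cx+d$ and $x_\gamma=\gamma^{-1}\infty$. Let $\mu$ be the Patterson–Sullivan measure. We use the following standard facts [BD, §2].

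* **(S1)** If $e\ne\gamma\to x$, then $j(\gamma,x)=c(x-x_\gamma)$ with $|c|\asymp\|\gamma\|$ and $|x-x_\gamma|\asymp1$. Both $\frac d{dx}\gamma x$ and $|\gamma x-\gamma\infty|$ are $\asymp\|\gamma\|^{-2}$.
* **(S2)** For reduced products, $\|\gamma_1\gamma_2\|\asymp\|\gamma_1\|\|\gamma_2\|$. The length of $\gamma$ is $\ll1+\log\|\gamma\|$. There are $O(T^{2\delta})$ elements of norm at most $T$.
* **(S3)** Every interval $J$ has $\mu(J)\ll|J|^\delta$. The intervals $\gamma I_a$ with $\gamma\to I_a$ and $\|\gamma\|\asymp T$ have measure $\asymp T^{-2\delta}$ and bounded overlap.

### 2.3. Transfer operators

Let $(\rho,V)$ be a finite-dimensional unitary representation of $\Gamma_1$, and let $s=\sigma+ib$. Fix a parity $\iota\in\{0,1\}$, and write $j^{-2s}$ for $\operatorname{sgn}(j)^\iota|j|^{-2s}$. For a set of words $E$, define an operator on $C^1(I,V)$ by
$$\mathcal L_Ef(x)=\sum_{\gamma\in E,\ \gamma\to x}j(\gamma,x)^{-2s}\rho(\gamma)^{-1}f(\gamma x).$$
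The series $\mathcal P_s=\mathcal L_{\Gamma_1}$ converges for $\sigma>\delta$. Our main technical result is the following.

**Theorem 2.2.** *There are $\eta_1=\eta_1(\delta)\in(0,\delta)$ and $m=m(\Gamma)$ with the following property. If $\rho$ has conductor at least $m$, then $\mathcal P_s$ continues holomorphically to $\delta-\eta_1\le\sigma\le2$. Its norm on $C^1(I,V)$ there is $O((1+|b|)^4)$, uniformly in $\rho$.*

For $T\ge2$, let $\mathcal Z=\mathcal Z(T)$ consist of the words of norm at least $T$ whose proper suffixes all have norm less than $T$. These words have norm $\asymp T$. Put $\|f\|_b=\|f\|_\infty+(1+|b|)^{-1}\|f'\|_\infty$.

By (S1) and (S3), $T^{-2\delta}\sum_{\gamma\in\mathcal Z,\gamma\to x}|f(\gamma x)|\ll\|f\|_{L^1(\mu)}+T^{-2}\|f'\|_\infty$. Hence, for $\delta-\epsilon\le\sigma\le3$,
$$\|\mathcal L_{\mathcal Z}f\|_b\ll T^{2\epsilon}\big(\|f\|_{L^1(\mu)}+T^{-2}\|f'\|_\infty\big).\tag{2.1}$$

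In the next two statements, $\epsilon\in(0,\delta/2)$ depends only on $\delta$, and $\delta-\epsilon\le\sigma\le3$.

**Proposition 2.3.** *There is $b_0$ such that $\|\mathcal L_{\mathcal Z}^2\|_b\le\frac12$ for every $\rho$, whenever $|b|\ge b_0$ and $|b|/2\le T\le2|b|$.*

**Proposition 2.4.** *For every $b_1$ there are $T$ and $m$ such that $\|\mathcal L_{\mathcal Z}\|_b\le\frac12$ whenever $|b|\le b_1$ and $\rho$ has conductor at least $m$.*

*Proof that these imply Theorem 2.2.* Let $\mathcal W$ be the set of words all of whose suffixes have norm less than $T$. Each reduced word is uniquely $wz_k\cdots z_1$ with $w\in\mathcal W$ and $z_i\in\mathcal Z$. So for $\sigma>\delta$,
$$\mathcal P_s=\sum_{k\ge0}\mathcal L_{\mathcal Z}^k\mathcal L_{\mathcal W}.$$
Take $b_1=2b_0$. On each horizontal strip of height one, a single $T\ll1+|b|$ makes this series converge uniformly for $\sigma\geq\delta-\epsilon$. We have $\|\mathcal L_{\mathcal W}\|_b\ll T^2$, and $\|\mathcal L_{\mathcal Z}\|_b\ll T$ by (2.1). Changing norms costs one more factor $1+|b|$. Take $\eta_1=\epsilon/2$. ∎

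## 3. Oscillatory integrals and vector valued functions

We use [BD, Theorem 2]. It provides $\epsilon_1>0$, depending only on $\delta$, such that
$$\Big|\int e^{i\xi\varphi}F\,d\mu\Big|\ll_{\Gamma_1,C}|\xi|^{-\epsilon_1}\qquad(|\xi|>1)\tag{3.1}$$
whenever $\|\varphi\|_{C^2}+\|F\|_{C^1}\le C$ and $|\varphi'|\ge1/C$ on the limit set.

*Proof of Proposition 2.3.* Let $\|f\|_b\le1$ and $g=\mathcal L_{\mathcal Z}f$. Expand $\int_{I_a}|g|^2d\mu$ as a sum over pairs $\gamma_1,\gamma_2\in\mathcal Z$. By (S1), each term has the form $\int_{I_a}e^{i\xi\varphi}F\,d\mu$, where
$$\xi=-2b(x_{\gamma_1}-x_{\gamma_2}),\qquad\varphi'(x)=\frac1{(x-x_{\gamma_1})(x-x_{\gamma_2})},\qquad\|F\|_{C^1}\ll T^{4\epsilon-4\delta}.$$
The bound on $F$ uses that $\rho$ is unitary and that the derivative of $f(\gamma_ix)$ is $O(|b|T^{-2})$. We may extend $F$ by zero, and $\varphi$ by $x$, on the other intervals. So (3.1) saves a factor $T^{-\epsilon_1/2}$ when $|x_{\gamma_1}-x_{\gamma_2}|\ge T^{-1/2}$.

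Each $x_\gamma$ lies within $O(T^{-2})$ of an interval $\gamma^{-1}I_{a'}$ as in (S3). So there are only $O(T^{4\delta-\delta/2})$ remaining pairs. With $\epsilon_2=\frac12\min(\epsilon_1,\delta)$, we get $\|g\|_{L^2(\mu)}^2\ll T^{4\epsilon-\epsilon_2}$.

Also $\|g'\|_\infty\ll T^{1+2\epsilon}$ by (2.1). Applying (2.1) to $g$ now gives $\|\mathcal L_{\mathcal Z}g\|_b\ll T^{4\epsilon-\epsilon_2/2}$. Take $\epsilon\le\epsilon_2/16$ and $b_0$ large. ∎

## 4. The expansion machinery

### 4.1. Some reductions

Let $\lambda$ be the regular representation of $\mathrm{SL}_2(\mathbb Z)$. Write $\rho(w)=\sum w(\gamma)\rho(\gamma)$. Powers of measures are convolution powers.

**Theorem 4.1.** *For each $\kappa\in(0,1]$ there are $c\in(0,1)$ and $C$ with the following property. Let $R\ge2$, and let $w:\mathrm{SL}_2(\mathbb Z)\to\mathbb C$ be supported on $\|\gamma\|\le R$, with $\|w\|_1\le1$ and $\|\lambda(|w|)\|\le R^{-\kappa}$. Then $\|\rho(w)\|\le R^{-c}$ for every $\rho$ of conductor at least $R^C$.*

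*Proof that Theorem 4.1 implies Proposition 2.4.* Let $|w|\le1$ be supported on $\mathcal Z(T)$. Haagerup's inequality [Ha] says that $\|\lambda(u)\|\le(n+1)^{3/2}\|u\|_2$ for $u$ supported on words of length at most $n$ in a free group. So $\|\lambda(|w|)\|\ll T^\delta(\log T)^{3/2}$. For large $T$, apply Theorem 4.1 to a constant multiple of $T^{-2\delta}w$, with $R=T^2$ and $\kappa=\delta/4$. This gives $\|\sum w(\gamma)\rho(\gamma)^{-1}\|\ll T^{2\delta-2c}$, where $c=c(\delta)$, once the conductor is large in terms of $T$.

Now let $|b|\le b_1$ and $\|f\|_b\le1$. Up to $O_{b_1}(T^{2\epsilon-2})$, both $\mathcal L_{\mathcal Z}f(x)$ and its derivative have the form $\sum w(\gamma)\rho(\gamma)^{-1}f(\gamma x)$ with $|w|\ll_{b_1}T^{2\epsilon-2\delta}$. Cut $I$ into $O(T^c)$ intervals of length $T^{-c}$, and replace $f$ by a constant on each. We obtain
$$\|\mathcal L_{\mathcal Z}\|_b\ll_{b_1}T^{2\epsilon}(T^{-c}+T^cT^{-2c}).$$
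Take $\epsilon\le c/4$ and $T$ large. ∎

**Proposition 4.2.** *For each $\kappa\in(0,1]$ there is $C$ with the following property. Let $R\ge2$, and let $\nu$ be a symmetric probability measure on $\mathrm{SL}_2(\mathbb Z)$, supported on $\|\gamma\|\le R$, with $\|\lambda(\nu)\|\le R^{-\kappa}$. If $q\ge R^C$, then $\|\nu^n\|_{\ell^2(G_q)}^2\le q^{-11/4}$ for some $n\le C\log q/\log R$.*

*Proof that Proposition 4.2 implies Theorem 4.1.* We may assume that $\rho$ is irreducible, of conductor $q$. It is a tensor product of representations of conductor $p^k$, for $p^k\|q$. The kernel of $G_{p^k}\to G_{p^{k-1}}$ is normally generated by the $p^{k-1}$-th power of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. So in each factor this unipotent has an eigenvalue of order $p^k$. Conjugating by diagonal matrices gives at least $p^k/8$ eigenvalues. Hence $\dim\rho\ge q^{1/2}$ for large $q$.

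We may also assume $\|w\|_1\ge R^{-\kappa/2}$. Put $\nu_0=|w|/\|w\|_1$ and $\nu=\nu_0^**\nu_0$, and apply the proposition with $R^2$ and $\kappa/2$. Since $|(w^**w)^n|\le\nu^n$, Plancherel's formula gives
$$\|\rho(w)\|^{4n}\le\frac{|G_q|}{\dim\rho}\,\|\nu^n\|^2_{\ell^2(G_q)}\le q^{-1/4}.$$
As $n\ll_\kappa\log q/\log R$, the theorem follows. ∎

The rest of this section proves Proposition 4.2. For a matrix $M$, write $(M,m)$ for the greatest common divisor of $m$ and the entries of $M$.

### 4.2. Escape from hyperplanes

Put $\beta=\kappa/160$.

**Lemma 4.3.** *If $(M,m)=1$, then for all $t\in\mathbb Z$ and $n\ge1$,*
$$\nu^n\{g:\operatorname{tr}(Mg)\equiv t\bmod m\}\le2R\min(m,R^n)^{-\beta}.$$

*Proof.* Let $k$ be the largest integer with $R^{20k}\le\min(m,R^n)$. The claim is trivial if $k\le1$, so let $k\geq2$. The family of sets in question is invariant under translation, so it suffices to bound $\nu^{4k}$.

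For five solutions $g$ of norm at most $R^{4k}$, the determinant of the vectors $(g,1)\in\mathbb Z^5$ is divisible by $m$. Its absolute value is at most $120R^{16k}<m$, so it vanishes. Thus these solutions lie in an affine hyperplane of $M_2(\mathbb Q)$.

Put $\nu_1=\nu^k$, and let $b_d$ be the supremum of $\nu_1^{d+1}(W)$ over affine subspaces $W$ of dimension at most $d\le3$. If $W$ meets $\mathrm{SL}_2(\mathbb Z)$, its left stabilizer is not Zariski dense, and so is amenable. Cosets of amenable subgroups have $\nu_1$-measure at most $\|\lambda(\nu_1)\|\le R^{-\kappa k}$. In particular $b_0\le R^{-\kappa k}$. By Cauchy–Schwarz,
$$\nu_1^{d+1}(W)^2\le\sum_{g,g'}\nu_1(g)\nu_1(g')\,\nu_1^d(g^{-1}W\cap g'^{-1}W)\le R^{-\kappa k}+b_{d-1}.$$
Hence $b_3\le2R^{-\kappa k/8}$, which gives the lemma. ∎

Let $\epsilon>0$ be small, to be chosen last in terms of $\kappa$, and put $K=q^\epsilon$. Write $X\lesssim Y$ if $X\le K^{O(1)}Y$. The hidden exponent may depend on $\kappa$ and on earlier hidden exponents, but never on $\epsilon$. Taking $C$ large, we may assume that $K$ exceeds $2R$, $\log q$ and the number of divisors of $q$.

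Suppose that Proposition 4.2 fails. Then for some $n=2^i\lceil\log q/\log R\rceil$ with $i\le2/\epsilon$, we have $\|\nu^{2n}\|_2>K^{-1}\|\nu^n\|_2$ on $G_q$. The weighted Balog–Szemerédi–Gowers theorem [Ta, §1.4] gives a $K^{O(1)}$-approximate group $A\subset G_q$ with $|A|\lesssim\|\nu^n\|_2^{-2}$ and $\nu^n(xA)\gtrsim1$ for some $x$.

For each $j\le n$, some left translate of $A$ then has $\nu^j$-measure $\gtrsim1$. So $\nu^{2j}(A^2)\gtrsim1$. Replace $A$ by $A^2$ and put $N=|A|^{1/3}$. For bounded $k$, we now have
$$N\lesssim q^{11/12},\qquad|A^k|\lesssim|A|,\qquad\nu^{2j}(A)\gtrsim1\quad(j\le n).\tag{4.1}$$

For $E\subset A^k$ we have $|E|\,\nu^{2n}(A)\le\sum_{z\in A^{k+1}}\nu^{2n}(Ez^{-1})$. Combine this with Lemma 4.3, divide out the common factor of $M$ and the modulus, and sum over the divisors of $q$. For all $M$, $t$ and $J\ge1$, this gives
$$\#\{y\in A^k:(\operatorname{tr}(My)-t,q)>J\cdot(M,q)\}\lesssim|A|J^{-\beta}.\tag{4.2}$$

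Write $[x,x']=xx'-x'x$. Its first entry is $x_{12}x'_{21}-x_{21}x'_{12}$. We apply (4.2) in turn to $x_1$, $x_2$ and $y$ in $A^k$. Outside a proportion $K^{-C'}$ of triples, for any fixed $C'$, we find
$$((x_1)_{12},q)\lesssim1,\qquad([x_1,x_2],q)\lesssim1,\qquad(\operatorname{tr}([x_1,x_2]y),q)\lesssim1.\tag{4.3}$$

### 4.3. The trace set

**Lemma 4.4.** *Let $x_1,x_2,y\in G_q$, and put $\xi=[x_1,x_2]$ and $D=(\operatorname{tr}(\xi y),q)$.*

1. *The number of elements of $G_q$ commuting with $x_1$ and $x_2$ is $\lesssim D^4$.*
2. *The number of $y'\in G_q$ with the same triple $(\operatorname{tr}y,\operatorname{tr}x_1y,\operatorname{tr}x_2y)$ as $y$ is $\lesssim D^7$.*

*Proof.* Put $x^\circ=(x_{11}-x_{22},x_{12},x_{21})$. Up to sign, the entries of $[x,x']$ are the $2\times2$ minors of $(x^\circ,x'^\circ)$. If $g$ commutes with $x_1$ and $x_2$, it follows that each coordinate of $g^\circ$ annihilates $\xi$. So $g$ is scalar modulo $q/D$, which proves (1).

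For (2), put $z=y'-y$. For traceless $z$ we have the identity
$$[\xi,z]=\operatorname{tr}(x_2z)(2x_1-\operatorname{tr}x_1)-\operatorname{tr}(x_1z)(2x_2-\operatorname{tr}x_2).$$
So $[\xi,z]=0$, and hence $2\ell(\xi)z=2\ell(z)\xi$ for every linear form $\ell$. With $\Delta=\operatorname{tr}(\xi y)$ and $u=\operatorname{tr}(zy)$, this gives $2\Delta z=2u\xi$. From $\det(y+z)=1$ we get $u=\det z$. Therefore
$$4u(\Delta^2-u\det\xi)=0.$$

Work modulo $p^k\|q$, and put $v=v_p(D)$. If $2v\ge k$, there are at most $p^{2v}$ values of $u$. Otherwise there are two cases. If $v_p(u\det\xi)>2v$, then $4p^{2v}u=0$. If not, then $v_p(\det\xi)\le2v$ and $4p^{2v}(\Delta^2-u\det\xi)=0$. So there are at most $2(4,p^k)p^{4v}$ values of $u$ modulo $p^k$, and $\lesssim D^4$ modulo $q$. Each leaves at most $(2D)^3$ choices for $z$. ∎

**Lemma 4.5.** *Fix $k$ and $C'$. There is $Y\subset\mathbb Z/q$ with $|Y|\lesssim N$ such that all but $K^{-C'}|A|$ elements of $A^k$ have trace in $Y$. Each element of $Y$ is the trace of $\gtrsim N^2$ elements of $A^k$.*

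*Proof.* Let $B\subset A^k$ with $|B|\ge K^{-C'}|A|$, and let $x_1,x_2,y$ be independent and uniform in $B$. Let $H$ denote Shannon entropy, and put
$$h=H(\operatorname{tr}y),\qquad h'=H(\operatorname{tr}x_1y\mid x_1,\operatorname{tr}y).$$
We claim that $h\le\log N+O(\log K)$. The estimates (4.3) hold with probability at least $1-1/K$. The exceptional event contributes $O(K^{-1}\log q)=O(1)$ to the entropies below.

By Lemma 4.4(2),
$$\log|A|\le H(\operatorname{tr}y,\operatorname{tr}x_1y,\operatorname{tr}x_2y\mid x_1,x_2)+O(\log K)\le h+2h'+O(\log K).$$

Next, the triple $\mathbf t=(\operatorname{tr}x_1,\operatorname{tr}y,\operatorname{tr}x_1y)$ has entropy at least $2h+h'$. Let $g$ be uniform in $A$ and independent. The pair $\mathbf x=(gx_1g^{-1},gyg^{-1})$ lies in $A^{k+2}\times A^{k+2}$ and determines $\mathbf t$. By Lemma 4.4(1),
$$2\log|A|+O(\log K)\ge H(\mathbf x)\ge H(\mathbf t)+H(\mathbf x\mid x_1,y)\ge2h+h'+\log|A|-O(\log K).$$
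Eliminating $h'$ proves the claim.

Let $Y$ be the set of traces taken at least $K^{-C''}N^2$ times on $A^k$. Then $|Y|\lesssim N$. Let $B$ be the set of elements with trace outside $Y$. If $|B|\ge K^{-C'}|A|$, then $h\ge\log N+(C''-C')\log K$. This contradicts the claim when $C''$ is large. ∎

**Lemma 4.6.** *Let $B\subset A^k$ with $|B|\gtrsim|A|$. Let $a\in A^2$ with $(a_{12},q)\lesssim1$, and put $t=\operatorname{tr}a$. If $U$ contains the traces of $B\cup aB$, then $t(u-u')=v-v'$ has $\gtrsim N^3$ solutions in $U^4$.*

*Proof.* By (4.2), choose $a'\in A$ with $([a,a'],q)\lesssim1$. Use (4.2) and Lemma 4.5 to discard at most half of $B$. We may then assume that every $y\in B$ has $(\operatorname{tr}([a,a']y),q)\lesssim1$, and that $\operatorname{tr}(a'y)$ and $\operatorname{tr}(a^{-1}y)$ lie in a set $Y$ of size $\lesssim N$.

By Lemma 4.4(2), the triple $(\operatorname{tr}y,\operatorname{tr}ay,\operatorname{tr}a'y)$ takes $\gtrsim N^3$ values on $B$. So the pair $(u,v)=(\operatorname{tr}y,\operatorname{tr}ay)$ takes $\gtrsim N^2$ values. Since $a+a^{-1}=t$, we have $tu-v=\operatorname{tr}(a^{-1}y)\in Y$. Cauchy–Schwarz gives the result. ∎

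### 4.4. Multipliers

Take $Y$ from Lemma 4.5 with $k=2$ and $C'=1$. By (4.2), choose $a\in A$ such that $a_{12}$ and $t=\operatorname{tr}a$ both have greatest common divisor $\lesssim1$ with $q$. Let $r(x)$ count the representations of $x$ as a difference in $Y$. Lemma 4.6, applied to $B=\{y\in A:\operatorname{tr}y,\operatorname{tr}ay\in Y\}$, gives
$$N^3\lesssim\sum_xr(x)r(tx)\le(t,q)^{1/2}\sum_xr(x)^2.$$
By the Balog–Szemerédi–Gowers theorem [TV], there is $U\subset Y$ with $|U|\gtrsim N$ and $|U+U|\lesssim N$.

Put $P=U-U$. Call an integer $\xi$ a *multiplier* if $\xi P$ is covered by $\lesssim1$ translates of $P$. The Plünnecke inequalities and Ruzsa's covering lemma [TV] show that $P+P$ is covered by $\lesssim1$ translates of $P$. So a bounded number of ring operations turns multipliers into multipliers, with a larger hidden exponent. This device goes back to Katz and Tao [KT].

**Lemma 4.7.**

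1. *The multipliers with a given hidden exponent occupy $\lesssim N$ classes modulo $q$.*
2. *There is $C_1=C_1(\kappa)$ such that, for $K^{C_1}\le r\le q$, the interval $[-2r,2r]$ contains at least $r^{\beta/2}$ multipliers. Their hidden exponent is independent of $r$.*

*Proof.* (1) If $\xi$ is a multiplier, then $\xi(u-u')\in P+P$ for $\gtrsim N^2$ pairs $u,u'\in U$. Each element of $U$ is the trace of $\gtrsim N^2$ elements of $A^2$. So by (4.2), only $\lesssim N^2J^{-\beta}$ pairs have $(u-u',q)>J$. For a suitable $J\lesssim1$, half of the pairs belonging to $\xi$ therefore have $(u-u',q)\le J$. Each such pair belongs to at most $J|P+P|\lesssim N$ classes $\xi$. Double counting gives (1).

(2) Let $B=\{y\in A^2:\operatorname{tr}y\in U\}$, so that $|B|\gtrsim|A|$. Let $j$ be the largest integer with $R^{4j}\le r$. Let $g,g'\in\mathrm{SL}_2(\mathbb Z)$ be independent, with law $\nu^{2j}$ conditioned on reduction into $A$. By Cauchy–Schwarz,
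$$\mathbb E\,|gB\cap g'B|\ge|B|^2/|A^3|\gtrsim|A|.$$
So $a=g^{-1}g'$ satisfies $|B\cap a^{-1}B|\gtrsim|A|$ with probability $\gtrsim1$.

By (4.1), the law of $a$ is $\lesssim\nu^{4j}$. By Lemma 4.3, the event $(a_{12},q)>J$ has probability $\lesssim\min(J,r)^{-\beta}$, and each value of $\operatorname{tr}a$ has probability $\lesssim r^{-\beta}$. Hence $\gtrsim r^\beta$ integers $t\in[-2r,2r]$ are traces of elements $a$ for which Lemma 4.6 applies to $B\cap a^{-1}B$ and $U$.

For such a $t$, that lemma gives $U'\subset U$ with $|U'|\gtrsim N$ such that $tU'$ lies in a translate of $U$. By Ruzsa's lemma, $P$ is covered by $\lesssim1$ translates of $U'-U'$. Since $t(U'-U')\subset P$, the integer $t$ is a multiplier. ∎

The next lemma is a variant, over $\mathbb Z$, of the quotient set argument of Glibichuk and Konyagin [GK].

**Lemma 4.8.** *For each $\sigma>0$ there is $k$ with the following property. Let $r$ be large, and let $S_0\subset[-r,r]\cap\mathbb Z$ with $|S_0|\ge r^\sigma$. Then there are integers $d\ne0$ and $H\ge r$ with $|d|H\le r^k$, and a set $S\subset[-H,H]\cap\mathbb Z$ with $|S|\ge H^{0.99}$, such that each element of $dS$ arises from $S_0$ by at most $k$ ring operations.*

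*Proof.* Start with $(d,S,H)=(1,S_0,\lceil r\rceil)$ and iterate the following step. Put $M=|S|$, and let $\tau=H^{o(1)}$ bound the number of divisors of every positive integer up to $2H$. Let $E(l)$ count the solutions of $l(s_1-s_2)=s_3-s_4$ in $S$. Then $\sum_{l\ge1}(E(l)-M^2)\le\tau M^3$.

So the least $l\ge1$ with $E(l)\le2M^2$ is at most $\tau M$. By Cauchy–Schwarz, $|S+lS|\ge M^2/2$. By minimality, or trivially if $l=1$, there is a solution of $(l-1)(s_1-s_2)=s_3-s_4$ with $f=s_1-s_2\ne0$. Both $df$ and $dlf$ are sums of at most two differences from $dS$, and
$$d^2f\,(S+lS)=df\cdot dS+dlf\cdot dS.$$
Pass to $(d^2f,\ S+lS,\ 2\tau MH)$.

This step nearly squares $M$ and multiplies $H/M$ by at most $4\tau$. After $i$ steps, $M\ge r^{2^i\sigma-o(1)}$ and $H/M\le r^{1+o(1)}$. Stop when $2^i\sigma\ge200$. ∎

*Proof of Proposition 4.2.* Take $k$ from Lemma 4.8 with $\sigma=\beta/3$, and put $r=q^{1/(200k)}$. If $\epsilon$ is small, Lemmas 4.7(2) and 4.8 give $d$, $H$ and $S$ such that $dS$ consists of multipliers. Lemma 4.7(2) also gives a multiplier of absolute value between $r^{\beta/1000}$ and $r^{0.005}$. A bounded power $w$ of it satisfies $2H<|w|\le H^{1.01}$.

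Let $L\le200k$ be the largest integer with $|d||w|^L\le q/2$. The numbers
$$d\sum_{i<L}s_iw^i\qquad(s_i\in S)$$
are multipliers, and they are distinct modulo $q$. Their number is
$$|S|^L\ge|w|^{0.98L}\ge\big(q/(2|dw|)\big)^{0.98}\ge q^{0.97}.$$
By Lemma 4.7(1) and (4.1), $q^{0.97}\le K^{O_\kappa(1)}q^{11/12}$. This is false for small $\epsilon$. ∎

## 5. Uniform mixing of the Haar measure

### 5.1. Orbital sums

Let $\eta_1$ and $m$ be as in Theorem 2.2. Choose $q_0$ by Lemma 2.1.

**Proposition 5.1.** *Let $\rho$ have conductor at least $m$, and let $\phi$ be supported in a fixed compact subset of $M_2(\mathbb R)\setminus\{0\}$. Then for $R\ge1$,*
$$\Big\|\sum_{\gamma\in\Gamma}\phi(\gamma/R)\rho(\gamma)\Big\|\ll R^{2\delta-\eta_1}\|\phi\|_{C^7}.$$

*Proof.* Splitting into cosets and taking adjoints, we may sum over $\Gamma_1$, with $\rho(\gamma)^{-1}$ in place of $\rho(\gamma)$. We may assume that $R$ is large and that $\phi$ has parity $\iota$.

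First let $\varphi$ have parity $\iota$ and be supported in a fixed annulus of $\mathbb R^2$. Put $f_s(y)=\int_0^\infty\varphi(uy,u)u^{2s-1}du$. Its $C^1$ norm is $\ll(1+|b|)^{-6}\|\varphi\|_{C^7}$. Since $\gamma\binom x1=j(\gamma,x)\binom{\gamma x}1$, Mellin inversion gives, for $x\in I$, $v\in V$ and $H\geq1$,
$$\sum_{\gamma\to x}\varphi\big(H^{-1}\gamma\tbinom x1\big)\rho(\gamma)^{-1}v=\frac1{\pi i}\int_{\sigma=2}H^{2s}\,\mathcal P_s(f_sv)(x)\,ds\ll H^{2\delta-2\eta_1}\|\varphi\|_{C^7}|v|.\tag{5.1}$$
The bound follows by moving the contour to $\sigma=\delta-\eta_1$.

Now put $H=R^{1/2}$. Each $\gamma$ with $\phi(\gamma/R)\neq0$ is uniquely a reduced product $\gamma_1\gamma_2$ with $\gamma_2\in\mathcal Z(H)$. Let $(c,d)$ be the bottom row of $\gamma_2$, and put $x=\gamma_2\infty$. The product is reduced exactly when $\gamma_1\to x$. Moreover $\gamma_2=\binom x1(c,d)+O(H^{-1})$. With $\varphi(v)=\phi(v\cdot(c,d)/H)$, it follows that
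$$\phi(\gamma_1\gamma_2/R)=\varphi\big(H^{-1}\gamma_1\tbinom x1\big)+O(R^{-1}\|\phi\|_{C^1}).$$
Both values vanish unless $\|\gamma_1\|\ll H$. Apply (5.1) for each of the $O(H^{2\delta})$ words $\gamma_2$. The total is $\ll(R^{2\delta-\eta_1}+R^{2\delta-1})\|\phi\|_{C^7}$. ∎

### 5.2. Exponential decay of the matrix coefficients

*Proof of Theorem 1.2 for convex cocompact $\Gamma$.* View $\psi_i^{\rm new}$ as a function $\Psi_i:G\to V_q^{\rm new}$ with $\Psi_i(\gamma g)=\rho(\gamma)\Psi_i(g)$. Choose $\chi\in C_c^\infty(G)$ with $\sum_\gamma\chi(\gamma\,\cdot)=1$ on $\Gamma\mathcal Q$. Put $f_i=\chi\Psi_i$, so that $\|f_i\|_{C^1}\ll\mathcal S(\psi_i)$. Unfolding gives
$$\langle a_t\psi_1^{\rm new},\psi_2^{\rm new}\rangle=\sum_{\gamma\in\Gamma}\int_G\langle\rho(\gamma)f_1(\gamma^{-1}ga_t),f_2(g)\rangle\,dg.$$

Write $g=(v\mid w)$ by columns, with $w=v^\perp/|v|^2+uv$. Then $dg$ is a constant multiple of $dv\,du$. Put $R=e^{t/2}$ and $X=\gamma/R$, and let $\bar X=\gamma^{-1}/R$ be the adjugate of $X$. Substitute $v=Xv'$. Then $dv=e^{-t}dv'$ and $\gamma^{-1}ga_t=(v'\mid\bar Xw)$. Up to a constant, the matrix coefficient is
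$$e^{-t}\iint\sum_\gamma\langle\rho(\gamma)F_1(\gamma/R),F_2(\gamma/R)\rangle\,dv'du,$$
where
$$F_1(X)=f_1(v'\mid\bar Xw),\qquad F_2(X)=f_2(Xv'\mid w),\qquad w=\frac{(Xv')^\perp}{|Xv'|^2}+uXv'.$$
These formulas do not involve $t$. They make sense for all $X\in M_2(\mathbb R)$ with $Xv'\ne0$, because $\det(v'\mid\bar Xw)=\det(Xv'\mid w)=1$.

The integrand vanishes unless $|v'|$, $|Xv'|$ and $\|X\|$ are $\asymp1$ and $u\ll1$. After a cutoff, $F_i$ is therefore supported in a fixed compact subset of $M_2(\mathbb R)\setminus\{0\}$, and $\|F_i\|_{C^1}\ll\mathcal S(\psi_i)$.

Take a partition of unity at scale $h$ on this set. It has $O(h^{-4})$ members, each of $C^7$ norm $O(h^{-7})$. Freeze $F_1$ and $F_2$ on the support of each member. By Proposition 5.1, the sum over $\gamma$ is
$$\ll(hR^{2\delta}+h^{-11}R^{2\delta-\eta_1})\,\mathcal S(\psi_1)\mathcal S(\psi_2).$$
Choosing $h=R^{-\eta_1/12}$ gives (1.2) with $\eta=\eta_1/24$. ∎

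To treat the finitely many old levels, we need one more fact about functions that are odd under $-e$.

**Lemma 5.2.** *Let $\Gamma_1$ be any finite index subgroup of $\Gamma(3)$. For odd $\phi$ and trivial $\rho$, Proposition 5.1 holds for $\Gamma_1$, with some $\eta_1>0$ depending on $\Gamma_1$.*

*Proof.* Sections 2 and 3 apply to $\Gamma_1$. Take $\iota=1$, and let $\mathcal L$ be the operator given by the words of length one, so that $\mathcal P_s=(1-\mathcal L)^{-1}$. By Proposition 2.3 and compactness, it suffices to show that $1-\mathcal L$ is invertible for $\sigma=\delta$. By the usual Lasota–Yorke inequality, $\mathcal L$ then has essential spectral radius less than one.

Suppose that $\mathcal Lf=f\ne0$. Then $f$ does not vanish identically on the limit set, since otherwise $\mathcal L^nf\to0$. We have $|f|\le\mathcal L^+|f|$, where $\mathcal L^+$ has the weights $|j|^{-2\delta}$. This operator preserves the measure $(1+x^2)^\delta d\mu$, so equality holds on the limit set. Hence $f$ has no zero there, and every term of $\mathcal L^nf(x)$ has the same argument as $f(x)$.

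Evaluating at attracting fixed points gives $\operatorname{sgn}(\operatorname{tr}\gamma)e^{-ib\ell(\gamma)}=1$ for all $\gamma\ne e$, where $\ell$ is the translation length. The lengths generate a dense subgroup of $\mathbb R$ [Da]. So $b=0$ and all traces are positive.

Now take $g,h\in\Gamma_1$ with disjoint axes. Diagonalize $g$, and let $x_1,x_2>0$ be the fixed points of $h$. The ratios $\operatorname{tr}(g^nh^{\pm n})/(\operatorname{tr}g^n\operatorname{tr}h^n)$ tend to $x_1/(x_1-x_2)$ and $x_2/(x_2-x_1)$. One of these is negative, a contradiction. ∎

*Proof of Theorem 1.1.* The old and new parts are orthogonal and invariant under $a_t$. The Burger–Roblin measures annihilate the new part, and Theorem 1.2 bounds its matrix coefficient.

The old part descends to a function $\bar\psi$ of level $q'=(q,q_0)$. With $D=[\Gamma(q'):\Gamma(q)]$, Cauchy–Schwarz gives $\|\bar\psi\|_{C^1}\ll D^{-1/2}\mathcal S(\psi)$. Lifting from level $q'$ to level $q$ multiplies both the matrix coefficient and the main term by $D$. So it suffices to prove (1.1) for each of the finitely many groups $\Gamma_1=\Gamma(3q')$ at level one.

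For even functions, this is [OW, Theorem 1.1] at level one for $\pm\Gamma_1$, which rests on Stoyanov's mixing theorem. For odd functions, the main term vanishes. In that case we repeat the preceding proof with $\chi$ even. The product $F_1F_2$ is then odd in $X$, and Lemma 5.2 replaces Proposition 5.1. ∎

## 6. Resonance free regions and groups with cusps

*Proof of Theorem 1.5 for convex cocompact $\Gamma$.* The resolvent is the direct sum of the resolvent at level $(q,q_0)$ and a new part. For $\Re s>\delta$, the new part has kernel $\sum_\gamma r_s(z,\gamma w)\rho(\gamma)$, where $\rho$ acts on $V_q^{\rm new}$.

The free resolvent kernel $r_s$ is holomorphic for $\Re s>0$. At large distance $d$, it equals $c(s)(2\cosh d)^{-s}+O(e^{-(\Re s+1)d})$ with $c$ holomorphic [Bo]. The remainders are summable for $\Re s>0$. For $z=gi$ and $w=g'i$, we have $2\cosh d(z,\gamma w)=\|g^{-1}\gamma g'\|_{\rm HS}^2$.

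Insert a smooth dyadic partition of unity. By Proposition 5.1, the terms with $\|\gamma\|\asymp R$ contribute $O(R^{2\delta-\eta_1-2\Re s})$, locally uniformly in $s,z,w$. So the new part is holomorphic for $\Re s>\delta-\eta_1/2$. ∎

*Proof of Theorems 1.2 and 1.5 when $\Gamma$ has parabolic elements.* Here $\delta>1/2$. Let $k_R$ be the integral operator with kernel $1_{d(z,w)\le2\log R}$. It acts on eigenfunctions of eigenvalue $s(1-s)$ by a scalar. This scalar is $\gg R^{2s}$ for $s\in[\frac12,1]$, and $O(R\log R)$ for $\Re s=\frac12$.

Comparison with $k_R$ on $L^2(\mathbb H^2)$ gives $\|\lambda(1_{\|\gamma\|\le R})\|\ll R\log R$. Also $\Gamma$ has $O(R^{2\delta})$ elements of norm at most $R$. So Theorem 4.1 applies, with radius $R^2$ and $\kappa=(2\delta-1)/4$. It gives $c=c(\delta)>0$ such that
$$\langle k_RF,F\rangle\ll_\Omega R^{2\delta-2c}\|F\|^2\tag{6.1}$$
for new functions $F$ supported over a compact set $\Omega\subset\Gamma\backslash\mathbb H^2$. This holds once $R$ is large and $q_0$ is chosen in terms of $R$.

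Fix $s_1$ with $\max(\frac12,\delta-c)<s_1<\delta$. Suppose that $\phi$ is a normalized new eigenfunction with parameter $s\ge s_1$. Choose smooth functions with $\chi_1^2+\chi_2^2=1$ on $\Gamma\backslash\mathbb H^2$, where $\chi_1$ is supported in a compact set $\Omega$ and $\chi_2$ in the cusps and funnels. On every cover, the Dirichlet spectrum of these ends lies in $[\frac14,\infty)$. With $F=1_\Omega\phi$, the localization formula gives
$$s(1-s)\ge\|\nabla(\chi_2\phi)\|^2-O(\|F\|^2)\ge\tfrac14-O(\|F\|^2).$$
So $\langle F,\phi\rangle=\|F\|^2\gg1$. The spectral theorem now gives $\langle k_RF,F\rangle\ge c'R^{2s_1}-O(R\log R)$, with $c'>0$ independent of $q$ and $R$. This contradicts (6.1) for a large fixed $R$.

The spectrum below $1/4$ consists of eigenvalues, so Theorem 1.5 follows. Moreover, the new part of $L^2(\Gamma(q)\backslash G)$ contains neither the trivial representation nor a complementary series of parameter at least $s_1$. By [Sh, Theorem 2.1], its matrix coefficients are $O_\epsilon(e^{(s_1-1+\epsilon)t})$ on unit eigenvectors of $\mathrm{SO}(2)$. Summing over $\mathrm{SO}(2)$-types costs first order $L^2$ Sobolev norms, and these are $\ll\mathcal S(\psi_i)$. This proves (1.2) for any $\eta<\delta-s_1$. ∎

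## 7. Upper bounds for the rate

*Proof of Theorem 1.4(1).* Choose $0\le f\in C_c^\infty(G)$ such that $\Phi=\sum_{\gamma\in\Gamma}f(\gamma\,\cdot)$ has positive Burger–Roblin measures. Fix a large $t$. Let $\psi_2$ be the $\Gamma(q)$-periodization of $f$, and let $\psi_1$ be that of $\sum_{\gamma\in\Gamma,\|\gamma\|\le Ce^{t/2}}f(\gamma\,\cdot)$. For a large constant $C$, unfolding shows that $\langle a_t\psi_1,\psi_2\rangle$ is at least the level one coefficient $\langle a_t\Phi,\Phi\rangle\asymp e^{(\delta-1)t}$.

Let $q\to\infty$ through primes. The old parts tend to zero in $L^2$, while eventually $\mathcal S(\psi_1)\ll e^{\delta t/2}$ and $\mathcal S(\psi_2)\ll1$. So (1.2) gives $1\ll e^{(\delta/2-\eta)t}$. ∎

For part (2), we work with groups congruent to the identity modulo $4$. Write $\mathrm e(z)=e^{2\pi iz}$, $y=\Im z$, and
$$\theta(z)=\sum_n\mathrm e(n^2z),\qquad J(\gamma,z)=\theta(\gamma z)/\theta(z).$$
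Let $\Delta_{1/2}\ge3/16$ be the Laplacian of weight $1/2$. It acts on $L^2$ functions satisfying $F(\gamma z)=\frac{J}{|J|}(\gamma,z)F(z)$ for $\gamma\in\Gamma$.

**Lemma 7.1.** *Suppose that $s(1-s)$ lies in the spectrum of $\Delta_{1/2}$, with $s>1/2$. Then every admissible rate satisfies $\eta\le\delta+\frac14-s$.*

*Proof.* For a large prime $q$, put
$$\Theta_q(z)=q^{-1/4}\Big(\sum_{n\equiv r\ (q)}\mathrm e(n^2z/q)\Big)_{r\bmod q}.$$
The classical transformation law (see [EZ, §5]) is $\Theta_q(\gamma z)=J(\gamma,z)\pi_q(\gamma)\Theta_q(z)$, where $\pi_q$ is a Weil representation of $G_q$. It is the sum of two inequivalent nontrivial irreducible representations, so it embeds in $V_q^{\rm new}$.

In the inner product $\langle\Theta_q(w),\Theta_q(z)\rangle$, the off-diagonal terms are exponentially small in $q$, and the diagonal is a Riemann sum. So, locally uniformly and with derivatives,
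$$\langle\Theta_q(w),\Theta_q(z)\rangle\to\int_{\mathbb R}\mathrm e(\xi^2(w-\bar z))\,d\xi=(-2i(w-\bar z))^{-1/2}.$$

Let $F$ be smooth, of weight $1/2$, and compactly supported modulo $\Gamma$. Then $\Psi_q=y^{1/4}\bar F\,\Theta_q$ transforms by $\pi_q$. So it defines a complex valued new function $\psi_q$ of level $q$, with $\mathcal S(\psi_q)\ll_F1$.

Let $M_tF(z)$ be the average of $\big(-i(w-\bar z)/|w-\bar z|\big)^{1/2}F(w)$ over the circle $d(z,w)=t$. On that circle, $|w-\bar z|^2=4\,\Im z\,\Im w\cosh^2(t/2)$. Hence the Hermitian coefficient $\langle a_t\psi_q,\psi_q\rangle$ tends to a fixed positive multiple of $\cosh(t/2)^{-1/2}\langle F,M_tF\rangle$. By (1.2),
$$|\langle F,M_tF\rangle|\ll_F e^{(\delta-\eta+1/4-1)t}.\tag{7.1}$$

The spherical mean $M_t$ is a function of $\Delta_{1/2}$ [Fa]. Applying it to $y^{s'}$ shows that its value at $s'(1-s')$ is
$$\frac1{2\pi}\int_0^{2\pi}|\alpha|^{-2s'}(\alpha/|\alpha|)^{1/2}\,d\vartheta,\qquad\alpha=\cosh\tfrac t2+e^{i\vartheta}\sinh\tfrac t2.$$
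Since $|\arg\alpha|<\pi/2$, this is $\gg e^{(s'-1)t}$ for $s'\in[\frac12,\frac34]$. It is $O((1+t)e^{-t/2})$ for $\Re s'=\frac12$.

Given $s_1\in(\frac12,s)$, choose $F$ whose spectral measure charges $\{s'>s_1\}$. Then $\langle F,M_tF\rangle\gg e^{(s_1-1)t}$ for large $t$. Compare this with (7.1) and let $s_1\to s$. ∎

*Proof of Theorem 1.4(2).* There are convex cocompact subgroups $\Gamma_0<\mathrm{SL}_2(\mathbb Z)$ with exponent $\delta_0$ arbitrarily close to $1$ [BK, §1]. We may take them congruent to the identity modulo $4$. Put $\lambda_0=\delta_0(1-\delta_0)$. Let $\phi>0$ be the ground state of $\Gamma_0\backslash\mathbb H^2$, which tends to zero at infinity. The constants below are absolute.

*Step 1: a domain with a large torsion function.* Choose $b>0$ such that all $b_j=2^jb$, $j\in\mathbb Z$, are regular values of $\phi$. Put $u_j=\min(1,(\phi/b_j-1)_+)$. Then
$$\sum b_j^2\,|\{\phi>b_j\}|\asymp\sum b_j^2\int u_j\asymp\|\phi\|^2,\qquad\sum b_j^2\int|\nabla u_j|^2=\lambda_0\|\phi\|^2.$$
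So for some $j$ and some component $\Omega$ of $\{\phi>b_j\}$, the function $u=u_j$ satisfies
$$|\Omega|+\lambda_0^{-1}\int_\Omega|\nabla u|^2\ll\int_\Omega u.$$

Solve $\Delta h=1$ on $\Omega$, with $h=0$ on the boundary. Since $\int u=\int\nabla u\cdot\nabla h\le\|\nabla u\|(\int h)^{1/2}$, we get $\int h\gg|\Omega|/\lambda_0$. By Jensen's inequality, $\int e^{h/2}\ge|\Omega|e^{c/\lambda_0}$ for some $c>0$. The function $v=1-e^{-h/2}$ vanishes on the boundary and satisfies
$$\int|\nabla v|^2e^{h/2}=\tfrac12\int v\le\tfrac12|\Omega|,\qquad\int v^2e^{h/2}\ge|\Omega|(e^{c/\lambda_0}-2).\tag{7.2}$$

*Step 2: a trial function of weight $1/2$.* Let $\tilde\Omega\subset\mathbb H^2$ be a component of the preimage of $\Omega$. It is simply connected, because $\phi$ is superharmonic. Its stabilizer $\Gamma'$ is finitely generated, hence convex cocompact and free. It is non-elementary, because $\Omega$ has Dirichlet eigenvalue $O(\lambda_0)<1/4$.

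The function $\frac12(h-\log y)$ is harmonic on $\tilde\Omega$. So $|f|^2y^{1/2}=e^{h/2}$ for some holomorphic $f$. It follows that $f(\gamma z)=\chi(\gamma)J(\gamma,z)f(z)$ for a unitary character $\chi$ of $\Gamma'$.

Put $F=vy^{1/4}f$, extended by zero. The operator $\Delta_{1/2}-\frac3{16}$ is $L^*L$, where $L$ is the Maass lowering operator, and $L$ annihilates $y^{1/4}f$. So the Rayleigh quotient of $F$ is
$$\frac3{16}+\frac{\int|\nabla v|^2e^{h/2}}{\int v^2e^{h/2}}\le\frac3{16}+e^{-c/\lambda_0},$$
by (7.2), when $\lambda_0$ is small.

*Step 3: removing the character.* Characters of finite order are dense among the unitary characters of $\Gamma'$. Multiplying $F$ by $e^{i\int\omega}$, for a small closed real one-form $\omega$ on $\Gamma'\backslash\mathbb H^2$, we can give $\chi$ finite order. This changes the Rayleigh quotient by an arbitrarily small amount.

Let $\Gamma=\ker\chi$, whose exponent is $\delta\le\delta_0$. On $\Gamma\backslash\mathbb H^2$, the operator $\Delta_{1/2}$ has a spectral point $s(1-s)$ with $s\ge\frac34-O(e^{-c/\lambda_0})$. On the other hand, $\frac\delta2+\frac14\le\frac34-\frac{\lambda_0}2$. So $s>\frac\delta2+\frac14$ when $\lambda_0$ is small. By Lemma 7.1, every admissible rate is at most $\delta+\frac14-s<\frac\delta2$. ∎

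## References

[BH] B. Bekka, J.-R. Heu, *Random products of automorphisms of Heisenberg nilmanifolds and Weil's representation*, Ergodic Theory Dynam. Systems 31 (2011).

[Bo] D. Borthwick, *Spectral theory of infinite-area hyperbolic surfaces*, 2nd ed., Birkhäuser, 2016.

[BD] J. Bourgain, S. Dyatlov, *Fourier dimension and spectral gaps for hyperbolic surfaces*, Geom. Funct. Anal. 27 (2017).

[BG] J. Bourgain, A. Gamburd, *Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$*, Ann. of Math. 167 (2008).

[BGS] J. Bourgain, A. Gamburd, P. Sarnak, *Generalization of Selberg's 3/16 theorem and affine sieve*, Acta Math. 207 (2011).

[BK] J. Bourgain, A. Kontorovich, *On representations of integers in thin subgroups of $\mathrm{SL}_2(\mathbb Z)$*, Geom. Funct. Anal. 20 (2010).

[BV] J. Bourgain, P. Varjú, *Expansion in $\mathrm{SL}_d(\mathbb Z/q\mathbb Z)$, $q$ arbitrary*, Invent. Math. 188 (2012).

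[CM] I. Calderón, M. Magee, *Explicit spectral gap for Schottky subgroups of $\mathrm{SL}(2,\mathbb Z)$*, arXiv:2303.17950.

[Da] F. Dal'bo, *Remarques sur le spectre des longueurs d'une surface et comptages*, Bol. Soc. Brasil. Mat. 30 (1999).

[EZ] M. Eichler, D. Zagier, *The theory of Jacobi forms*, Birkhäuser, 1985.

[EKP] T. Ekholm, H. Kovařík, F. Portmann, *Estimates for the lowest eigenvalue of magnetic Laplacians*, J. Math. Anal. Appl. 439 (2016).

[Fa] J. Fay, *Fourier coefficients of the resolvent for a Fuchsian group*, J. Reine Angew. Math. 293/294 (1977).

[Ga] A. Gamburd, *On the spectral gap for infinite index "congruence" subgroups of $\mathrm{SL}_2(\mathbb Z)$*, Israel J. Math. 127 (2002).

[GK] A. Glibichuk, S. Konyagin, *Additive properties of product sets in fields of prime order*, CRM Proc. Lecture Notes 43 (2007).

[Ha] U. Haagerup, *An example of a non nuclear $C^*$-algebra, which has the metric approximation property*, Invent. Math. 50 (1979).

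[He] H. Helfgott, *Growth and generation in $\mathrm{SL}_2(\mathbb Z/p\mathbb Z)$*, Ann. of Math. 167 (2008).

[JN] D. Jakobson, F. Naud, *Resonances and density bounds for convex co-compact congruence subgroups of $\mathrm{SL}_2(\mathbb Z)$*, Israel J. Math. 213 (2016).

[JNS] D. Jakobson, F. Naud, L. Soares, *Large covers and sharp resonances of hyperbolic surfaces*, arXiv:1710.05666.

[KT] N. Katz, T. Tao, *Some connections between Falconer's distance set conjecture and sets of Furstenburg type*, New York J. Math. 7 (2001).

[MN] M. Magee, F. Naud, *Explicit spectral gaps for random covers of Riemann surfaces*, Publ. Math. IHÉS 132 (2020).

[MOW] M. Magee, H. Oh, D. Winter, *Uniform congruence counting for Schottky semigroups in $\mathrm{SL}_2(\mathbb Z)$*, with an appendix by J. Bourgain, A. Kontorovich and M. Magee, J. Reine Angew. Math. 753 (2019).

[OW] H. Oh, D. Winter, *Uniform exponential mixing and resonance free regions for convex cocompact congruence subgroups of $\mathrm{SL}_2(\mathbb Z)$*, J. Amer. Math. Soc. 29 (2016).

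[Sa1] P. Sarkar, *Generalization of Selberg's 3/16 theorem for convex cocompact thin subgroups of $\mathrm{SO}(n,1)$*, arXiv:2006.07787.

[Sa2] P. Sarkar, *Generalization of Selberg's 3/16 theorem for geometrically finite thin subgroups of $\mathrm{SO}(n,1)$*, arXiv:2606.18674.

[Sh] Y. Shalom, *Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group*, Ann. of Math. 152 (2000).

[So] L. Soares, *Uniform resonance free regions for convex cocompact hyperbolic surfaces and expanders*, arXiv:2101.05757.

[Ta] T. Tao, *Expansion in finite simple groups of Lie type*, Amer. Math. Soc., 2015.

[TV] T. Tao, V. Vu, *Additive combinatorics*, Cambridge Univ. Press, 2006.

[We] B. Weisfeiler, *Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups*, Ann. of Math. 120 (1984).

[Zh] X. Zhang, *Expansion in $\mathrm{SL}_2(\mathbb Z/q\mathbb Z)$ and Zaremba's conjecture*, arXiv:2605.02518.
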